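# Forced Burgers turbulence and the Brownian growth-fragmentation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inviscid Burgers equation on the line, driven by a force that is white in time and Brownian in space. For every initial potential growing no faster than $|y|^{5/3}$, white noise data included, we prove that the velocity increments converge in law to the spectrally positive $3/2$-stable process. The same limit appears at small scales at any fixed time. We also determine the history of the shocks in this limit. Each shock carries an excursion of Brownian motion indexed by the Brownian tree. The gap between its backward characteristics is the local time of the excursion. The strengths of the shocks it has absorbed form the growth-fragmentation obtained by slicing a Brownian disk at heights. Along the way we prove, for the entropy solution, the Lévy closure found by Chabanol and Duchon for statistical solutions.

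## 1. Introduction

This paper concerns the randomly forced conservation law
$$\rho_t=\big(\tfrac12\rho^2\big)_x+\partial_tW\quad(t>0,\ x\in\mathbb R),\qquad \rho(\cdot,0)=U_0',\tag{1.1}$$
where $W$ is the two-sided Brownian sheet with covariance $8(|x|+|x'|-|x-x'|)\min(t,t')$. Any other amplitude reduces to this one by dilating $x$ and $\rho$. We ask which statistical state the force maintains at large times, and how the shocks of that state were formed.

### 1.1. Background

Put $\Phi(x,t)=\int_0^xW(z,t)\,dz$. The action of a path $\gamma\in H^1([s,t])$ is
$$\mathcal S(\gamma)=-\frac12\int_s^t\dot\gamma^2\,dr+\Phi(\gamma(t),t)-\Phi(\gamma(s),s)-\int_s^tW(\gamma(r),r)\dot\gamma(r)\,dr.\tag{1.2}$$
The last three terms are $\int\Phi(\gamma(r),dr)$ after integration by parts. They depend only on the increments $W(\cdot,r)-W(\cdot,s)$.

A potential $U_0:\mathbb R\to[-\infty,\infty)$ is *admissible* if it is upper semicontinuous, finite somewhere, and bounded above by $K(1+|y|)^{7/4}$ for some $K$. The entropy solution of (1.1) is the right derivative $\rho=u_x$ of
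$$u(x,t)=\max\{U_0(\gamma(0))+\mathcal S(\gamma):\gamma\in H^1([0,t]),\ \gamma(t)=x\}.$$
We write $\gamma_x$ for the rightmost maximizer, which is the backward characteristic from $(x,t)$. The *wedge* at $y$ is the potential equal to $0$ at $y$ and to $-\infty$ elsewhere. The law of the force is preserved by the scaling
$$\rho\mapsto\varepsilon^{-2}\rho(\varepsilon^3x,\varepsilon t),\qquad U_0\mapsto\varepsilon^{-5}U_0(\varepsilon^3y).\tag{1.3}$$

**Notation 1.1.** A *probe* is a pair $(r,f)$, where $r>0$ is a time lag and $f\ge0$ is continuous with compact support in $(0,\infty)$. Fix finitely many probes, with lags smaller than $t$. For $x\ge0$ put
$$D_r(x)=\gamma_x(t-r)-\gamma_0(t-r),\qquad N_{r,f}(x)=\sum_{\gamma_0(t-r)<y<\gamma_x(t-r)}f\big(\Delta\rho(y,t-r)\big),$$
where $\Delta$ denotes the jump in space. For $x<0$ use the obvious sign convention. Let
$$Y_t(x)=\big(\rho(x,t)-\rho(0,t),\ (D_r(x),N_{r,f}(x))_{(r,f)}\big).$$
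The jump of $Y_t$ at a shock $x$ records its strength $m=\Delta\rho(x,t)$ and the *gap* $\gamma_x(t-r)-\gamma_{x-}(t-r)$. It also records the strengths of its *ancestors*, the shocks lying inside that gap at time $t-r$.

### 1.2. Burgers equation without forcing

Groeneboom [10] found the law of the solution for white noise data. Carraro and Duchon [6] and Bertoin [3] showed that spectrally one-sided Lévy data remain Lévy. Their Laplace exponent, here $\psi(q)=\log\mathbb Ee^{-q\xi(1)}$, solves $\psi_t+\psi\psi_q=0$. Menon and Srinivasan [21] proposed a kinetic theory for Markov data and general convex Hamiltonians. Kaspar and Rezakhanlou [13] established it for bounded piecewise-deterministic data, and Ouaki [22] computed the generator of the solution for white noise data. All these results describe decaying turbulence.

### 1.3. Burgers equation with forcing

For several classes of forces a stationary state exists and is attracting; see E, Khanin, Mazel and Sinai [9], Bakhtin, Cator and Khanin [2], and the recent work [20]. These theorems give no formula for its law.

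For the force in (1.1), Chabanol and Duchon [7] found Lévy solutions whose exponent satisfies
$$\psi_t+\psi\psi_q=8q^2.\tag{1.4}$$
They work with statistical solutions, that is, with an evolution equation for the law. Their example is the one cited in [21, §1.5.3] for the forced Lax equation. The stationary solution of (1.4) is the stable exponent
$$\psi_*(q)=\tfrac4{\sqrt3}\,q^{3/2}.$$

In physics, maximizing (1.2) is the static Brownian force model of an elastic line. Le Doussal and Wiese [16] argued that its ground states form a Lévy process, and Le Doussal [15] related its avalanches to super-Brownian motion. These works anticipate, non-rigorously, the Lévy property of $D_r$ and the appearance of local times below.

### 1.4. Brownian motion indexed by the Brownian tree

We use the conventions of [17, §2]. Let $\mathbb N_z$ be the excursion measure of the Brownian snake. It describes a Brownian tree with Brownian labels, the root having label $z$. The local time $\ell^r$ is the continuous density, at $r$, of the image of the volume measure under the labels.

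Let $\mathbb N^*$ be the measure on positive excursions of Abraham and Le Gall [1]. An excursion has a boundary size $Z$, with $\mathbb N^*(Z\in dz)=\sqrt{3/2\pi}\,z^{-5/2}dz$. The components of the set where the label exceeds $r$ are again positive excursions, after subtracting $r$. Denote their boundary sizes by $Z^r_1\ge Z^r_2\ge\cdots$.

**Theorem 1.2** (Le Gall and Riera [19, Theorems 2 and 3]). *Under $\mathbb N^*(\cdot\mid Z=z)$, the process $r\mapsto(Z_j^r)_j$ is a self-similar growth-fragmentation started from $z$. It has the law of the perimeters of the components of the set of points at distance more than $r$ from the boundary, in a free Brownian disk of perimeter $z$.*

This is the *Brownian growth-fragmentation*. It was found by Bertoin, Curien and Kortchemski [4] as a scaling limit of random triangulations.

**Definition 1.3.** Let $(x_i,\omega_i)$ be a Poisson process of intensity $dx\otimes\frac12\mathbb N^*$. Let $Y_*$ be the two-sided Lévy process whose jump at $x_i$ is
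$$\Big(2Z,\ \big(\ell^r,\ \textstyle\sum_jf(2Z_j^r)\big)_{(r,f)}\Big)(\omega_i).$$
Its first coordinate is compensated to have mean zero, and so is stable with exponent $\psi_*$. The other coordinates are the sums of their jumps.

Our aim is to show that $Y_*$ describes the turbulence maintained by (1.1), whatever the initial data. The paper has the following plan.

1. Section 2 collects facts on the variational problem.
2. Section 3 solves an approximate equation with Poisson kicks.
3. Section 4 passes to the limit and computes the law of $Y_t$ for Lévy data.
4. Section 5 identifies the stationary law with $Y_*$.
5. Section 6 treats arbitrary data, using the coalescence of characteristics.

Our main results follow. Convergence in law refers to the Skorokhod topology on compact intervals. It includes the assertion that, with probability tending to one, $\rho$ is càdlàg on the intervals involved.

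**Theorem 1.4.** *Let $U_0$ be admissible, and either deterministic or independent of $W$.*

1. *If $U_0(y)\le K(1+|y|^{5/3})$ for some $K$, then $Y_t$ converges in law to $Y_*$ as $t\to\infty$.*
2. *Fix $x_0$ and $t>0$. Form the process $Y$ for the rescaled solution $(x,s)\mapsto\varepsilon^{-2}\rho(x_0+\varepsilon^3x,\varepsilon s)$ at time $s=t/\varepsilon$. It converges in law to $Y_*$ as $\varepsilon\to0$.*
3. *Let $\rho,\tilde\rho$ be driven by the same force, with continuous initial potentials that are $o(|y|^{5/3})$. If $R(t)=o(t^3)$, then*
$$\mathbb P\big[\rho(\cdot,t)=\tilde\rho(\cdot,t)\text{ on }[-R(t),R(t)]\big]\to1.$$

All three parts apply to white noise data and to a fluid initially at rest.

The force has only stationary increments in space, so the invariant measure is infinite: the level $\rho(0,t)$ has to be distributed according to Lebesgue measure. We consider two families of data.

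* **(L)** $\rho(\cdot,0)=c+\xi$, where $\xi$ is a centered two-sided spectrally positive Lévy process, independent of $W$, with $\mathbb E|\xi(1)|^{7/5}<\infty$. Put $\mathbb M=dc\otimes\mathbb P$ and $\kappa=1$.
* **(W)** $U_0$ is the wedge at $y$. Put $\mathbb M=dy\otimes\mathbb P$ and $\kappa=t$.

**Theorem 1.5.** *In both cases, for each $t>0$, the function $\rho(\cdot,t)$ is càdlàg $\mathbb M$-a.e. The pair $(\rho(0,t),Y_t)$ has distribution $\kappa\,\mathrm{Leb}\otimes\mathbf P_t$, where $\mathbf P_t$ is the law of a Lévy process with the exponent (3.5) below. Its first coordinate is spectrally positive, and the exponent $\psi(q,t)$ of that coordinate solves (1.4) by characteristics. In case (W),*
$$\psi(q,t)=\sqrt{p^2+\tfrac{16}3q^3},\quad\text{where $p>0$ solves}\quad\int_0^q\frac{dz}{\sqrt{p^2+\frac{16}3z^3}}=t.\tag{1.5}$$

**Theorem 1.6.** *In case (L), let $\xi$ be stable with exponent $\psi_*$. Then the distribution of $\rho(\cdot,t)$ under $\mathbb M$ does not depend on $t$, and $\mathbf P_t$ is the law of $Y_*$. Consequently:*

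1. *The shocks form a Poisson process of intensity $\sqrt{3/\pi}\,m^{-5/2}\,dx\,dm$, and have independent histories.*
2. *Given the strength $m$ of a shock, its gap and the ranked strengths of its ancestors, as functions of $r<t$, have the finite-dimensional laws of $(\ell^r,(2Z^r_j)_j)$ under $\mathbb N^*(\cdot\mid Z=m/2)$. So the ancestors form twice the Brownian growth-fragmentation.*
3. *Two backward characteristics issued at distance $x$ have merged by lag $r<t$ with probability $\exp(-p_*x/r^3)$, where $p_*=B(\frac13,\frac16)^3/144$.*

**Remark 1.7.** The space-time area enclosed by the two extreme characteristics of a shock corresponds to the volume of the excursion. By the volume law in [1], its distribution as $t\to\infty$ is that of $m^2/(4\chi_3^2)$, with $\chi^2_3$ a chi-square variable. The Ray–Knight theory of Le Gall [17] and Le Gall and Perkins [18] for $\ell^r$ becomes a description of the distance between Burgers characteristics. Our proofs use Galilean invariance, and we make no claim for other Hamiltonians.

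## 2. Preliminaries

Fix $t>0$. A *forcing* is a function $w$ on $\mathbb R\times[0,t]$ that vanishes on both axes, satisfies $|w(x,r)|\le K(1+|x|)^{3/4}$, and is either continuous or *kicked*. Kicked means $w(x,r)=\sum_{r_j\le r}\eta_j(x)$, with finitely many càdlàg functions $\eta_j$. Almost surely $W$ is a forcing.

We define $\mathcal S$ by (1.2) with $w$ in place of $W$. In the kicked case
$$\mathcal S(\gamma)=-\frac12\int\dot\gamma^2+\sum_j\int_0^{\gamma(r_j)}\eta_j .$$
So $\rho$ is the usual entropy solution between kicks, and $\eta_j$ is added to it at time $r_j$.

Let $\mathcal L(y,s;x,t)$ be the maximal action from $(y,s)$ to $(x,t)$, and put $\mathcal L(y;x)=\mathcal L(y,0;x,t)$. Paths attaining it are *geodesics*.

Recall that $U^n$ *hypo-converges* to $U$ if $\limsup U^n(y_n)\le U(y)$ whenever $y_n\to y$, and for each $y$ some sequence $y_n\to y$ has $U^n(y_n)\to U(y)$. Every sequence has a hypo-convergent subsequence, with upper semicontinuous limit [8, Theorem 8.5].

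**Lemma 2.1.**

1. *We have $\big|\mathcal L(y;x)+\frac{(x-y)^2}{2t}\big|\le C_t(1+K)^8(1+|x|+|y|)^{7/4}$.*
2. *Maximizers exist and form a compact subset of $C[0,t]$. If $\gamma,\gamma'$ are maximizers ending at $x\le x'$, then so are $\gamma\wedge\gamma'$ and $\gamma\vee\gamma'$. The same holds for geodesics with ordered endpoints.*
3. *Suppose $w_n\to w$ locally uniformly with $w$ continuous, $U^n$ hypo-converges to an admissible $U_0$, and $x_n\to x$. Suppose one constant $K$ serves for all $n$. Then $u_n(x_n,t)\to u(x,t)$. Any sequence of maximizers is precompact in $C[0,t]$, and its limits are maximizers.*

*Proof.* Write $\gamma$ as the linear path from $y$ to $x$ plus a path $h$. Then $\int\dot\gamma^2=(x-y)^2/t+\|\dot h\|_2^2$. The terms of (1.2) involving $w$ are bounded by
$$C_tK(1+|x|+|y|+\|\dot h\|_2)^{7/4}\le\tfrac14\|\dot h\|_2^2+C_t'(1+K)^8(1+|x|+|y|)^{7/4}.$$
This gives (1). It also shows that the superlevel sets of $U_0(\gamma(0))+\mathcal S(\gamma)$ are bounded in $H^1$.

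The terms involving $w$ pass to the limit along weakly convergent paths, also when $w_n\to w$. The kinetic term is weakly upper semicontinuous. This gives existence, compactness, and the upper bound in (3). For the lower bound, add to a maximizer an affine function tending to zero, so that it starts at a point $y_n$ with $U^n(y_n)\to U_0(\gamma(0))$ and ends at $x_n$.

The ordering follows from $\mathcal S(\gamma\wedge\gamma')+\mathcal S(\gamma\vee\gamma')=\mathcal S(\gamma)+\mathcal S(\gamma')$ and the same identity for the terms $U_0$. ∎

Thus $x\mapsto\gamma_x$ is nondecreasing and right-continuous, and it is continuous wherever the maximizer is unique. If two geodesics with ordered endpoints are both unique, any geodesic with intermediate endpoints lies between them.

The next lemma is a variant of a result of Kim and Pollard [14].

**Lemma 2.2.** *For the forcing $W$, a fixed admissible $U_0$ and a fixed $x$, the maximizer is almost surely unique.*

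*Proof.* Let $h(z,r)$ be smooth, with compact support disjoint from $\{z=0\}$. Adding $\theta\int_0^rh_z(z,r')\,dr'$ to $W$ is a Cameron–Martin shift. It adds $\theta\int h(\gamma(r),r)\,dr$ to the action. The maximal value is convex in $\theta$, hence differentiable at almost every $\theta$. By Fubini and equivalence of the laws, it is almost surely differentiable at $\theta=0$. Then all maximizers give the same value to $\int h(\gamma(r),r)\,dr$. Countably many such $h$ separate paths. ∎

The force vanishes on the line $x=0$. The next lemma shows that the geometry of geodesics does not see this.

**Lemma 2.3.** *For each $y$ there is a coupling of two copies $W,\tilde W$ of the sheet and a path $\zeta\in H^1([0,t])$ with $\zeta(0)=y$, such that $g$ is a $\tilde W$-geodesic if and only if $\zeta+g$ is a $W$-geodesic.*

*Proof.* Let $r_j=jt/n$, and use the kicks $\eta_j=W(\cdot,r_j)-W(\cdot,r_{j-1})$. Let $\zeta_n$ start at $y$ and have velocity $v_j$ on $(r_j,r_{j+1})$, where $v_0=0$ and $v_j=v_{j-1}-\eta_j(\zeta_n(r_j))$. Put
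$$\tilde\eta_j=\eta_j(\zeta_n(r_j)+\cdot)-\eta_j(\zeta_n(r_j)).$$
The point $\zeta_n(r_j)$ depends only on earlier kicks, so $(\tilde\eta_j)$ has the law of $(\eta_j)$. Summation by parts gives, for every $g$,
$$\mathcal S_n(\zeta_n+g)-\mathcal S_n(\zeta_n)=\tilde{\mathcal S}_n(g)-v_ng(t).\tag{2.1}$$

We have $\mathbb Ev_j^2=\frac{16t}n\sum_{i\le j}\mathbb E|\zeta_n(r_i)|$, which is bounded uniformly in $j\le n$ and $n$ by Gronwall's lemma. By Skorokhod's representation we may assume, along a subsequence, that both forcings converge locally uniformly, $\zeta_n$ converges weakly in $H^1$, and $v_n$ converges. The term $\int\dot\zeta_n^2$ cancels in (2.1), so (2.1) passes to the limit. The last term depends only on the endpoint of $g$, and the lemma follows. ∎

## 3. The equation with Poisson kicks

Call $(\xi,M)$ an *elementary pair* if it is a two-sided compound Poisson process with drift in $\mathbb R\times\mathbb R^d$ such that $\xi$ has only upward jumps, $\mathbb E\xi(1)\le0$, and the *marks* $M$ are nondecreasing. When we speak of its exponent
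$$\psi(q)=\log\mathbb Ee^{-q\xi(1)-M(1)},$$
$M$ stands for a fixed nonnegative combination of the marks.

**Lemma 3.1.** *Let the data $c+\xi$ evolve for a time $\tau$ without forcing. Let $b(x)$ be the starting point of $\gamma_x$, so that the solution is $\hat\rho(x)=(b(x)-x)/\tau$. Put $k=1-\tau\mathbb E\xi(1)$. Under $dc\otimes\mathbb P$, the triple*
$$\big(\hat\rho(0),\ \hat\rho-\hat\rho(0),\ M\circ b-M(b(0))\big)$$
*has distribution $k\,\mathrm{Leb}\otimes\hat{\mathbb P}$. Here $\hat{\mathbb P}$ is the law of an elementary pair whose first coordinate has mean $\mathbb E\xi(1)/k$. Its exponent satisfies*
$$\hat\psi(p+\tau\psi(p))=\psi(p)\qquad\text{if }p>0\text{ and }p+\tau\psi(p)>0.\tag{3.1}$$

*Proof.* We follow Bertoin [3], carrying the marks along. Put $X(y)=y-\tau\xi(y)$. It has a constant slope $\beta\ge1$ between downward jumps, and $X(y)/y\to k$. Let $a(v)$ be the largest minimizer of $y\mapsto\int_0^y(X-v)$. Then $b(x)=a(x+\tau c)$.

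At any minimizer $X(y-)\le v\le X(y)$, so $X$ is continuous there and equals $v$. The minimizer is unique for all but countably many $v$. Let $\theta_y$ recenter the path $\omega=(\xi,M)$ at $y$, and put
$$A_\pm=\Big\{\int_0^yX\ge0\text{ for all }\pm y>0\Big\},\qquad A=A_-\cap A_+ .$$
A continuity point $y$ is a minimizer for $v=X(y)$ exactly when $\theta_y\omega\in A$. The change of variables $dv=\beta\,dy$ therefore gives
$$\mathbb E\int F\big(a(v),\theta_{a(v)}\omega\big)\,dv=\beta\int\mathbb E[F(y,\omega);A]\,dy.\tag{3.2}$$
Since $a(v)/v\to1/k$, the ergodic theorem gives $\beta\,\mathbb P(A)=k$. So under $dv\otimes\mathbb P$ the pair $(a(v),\theta_{a(v)}\omega)$ has distribution $k\,\mathrm{Leb}\otimes\mathbb P^0$, where $\mathbb P^0=\mathbb P(\cdot\mid A)$.

Consider $V(x)=(a(x),M(a(x)))$ under $\mathbb P^0$. Its increments are stationary, because $dv$ is translation invariant. Its restrictions to $x>0$ and to $x<0$ depend on the two halves of $\omega$, which are independent under $\mathbb P^0$. Hence $V$ is a Lévy process.

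To identify it, let $a^+(v)$ be the largest minimizer over $y\ge0$, for $v\ge0$. Let $H_v$ be the first passage time of $X$ above $v$. Then $a^+(v)=H_v+a^+(0)\circ\theta_{H_v}$. For $\lambda>0$ put $g(v)=\mathbb Ee^{-\lambda a^+(v)-M(a^+(v))}$. The strong Markov property gives
$$g(v+h)=g(v)\,\mathbb Ee^{-\lambda H_h-M(H_h)}.$$

A point $y>0$ is a minimizer over the half-line when $\theta_y\omega\in A_+$ and an event depending on $\omega|_{[0,y]}$ occurs. Use the change of variables of (3.2) and the Markov property at the fixed point $y$. For almost every $v$, the recentered path after $a^+(v)$ is then independent of the path before it, and has law $\mathbb P(\cdot\mid A_+)$. So also
$$g(v+h)=g(v)\,\mathbb E^0e^{-\lambda a(h)-M(a(h))}.$$
Hence $V$ has the law of $(H_v,M(H_v))$. This process is compound Poisson with drift, and $\mathbb EH_1=1/k$.

Finally put $q=p+\tau\psi(p)>0$. The martingale
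$$e^{-p\xi(y)-M(y)-y\psi(p)}=e^{pX(y)/\tau-M(y)-qy/\tau}$$
is bounded up to time $H_v$. So $\mathbb Ee^{-qH_v/\tau-M(H_v)}=e^{-pv/\tau}$. As $\hat\rho(v)-\hat\rho(0)$ corresponds to $(H_v-v)/\tau$, this is (3.1). ∎

We now define the approximation. Take partitions of $[0,t]$, with mesh tending to zero, that contain the times $t-r$ of the probes. At the end of a step of length $\tau$, add an independent compensated Poisson process with jumps $4/n$ and rate $n^2\tau$. This adds $\tau\phi_n$ to the exponent, where
$$\phi_n(q)=n^2\big(e^{-4q/n}-1+4q/n\big)\to8q^2 .$$
The resulting forcings $w_n$ converge in law to $W$, locally uniformly [5]. Cairoli's maximal inequality on the blocks $|x|\le2^j$ shows that their best growth constants $K_n$ have all moments bounded uniformly in $n$.

In case (L), replace the Gaussian part of $\xi$ and its compensated jumps below $1/n$ by compensated Poisson jumps of size $1/n$, with the same variance. The resulting processes $\xi_n$ are elementary and centered, and they and their exponents converge to those of $\xi$. The inequalities of Doob and von Bahr–Esseen give $\mathbb E\sup_{|y|\le2^j}|\xi_n(y)|^{7/5}\le C2^j$. So $K_n'=\sup_y|\xi_n(y)|(1+|y|)^{-3/4}$ is bounded in $L^{7/5}$.

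Let $\mathcal K$ be the class of functions $\psi$ on $(0,\infty)$ such that $\psi(q)/q$ is nondecreasing and $\psi''$ is the Laplace transform of a positive measure $\nu_\psi$ on $[0,\infty)$. Put $\Pi_\psi=m^{-2}\nu_\psi$ on $(0,\infty)$. Exponents of elementary pairs belong to $\mathcal K$, and the members of $\mathcal K$ are analytic. The class is closed under pointwise limits. Along such limits the convergence is locally uniform and $\Pi_\psi$ converges vaguely.

Adding the mark $\lambda y+\sum_{0<z\le y}f(\Delta\xi(z))$ replaces the exponent $\psi$ by
$$\mathcal J_{\lambda,f}\psi(q)=\psi(q)-\lambda-\int(1-e^{-f(m)})e^{-qm}\,\Pi_\psi(dm).$$
This operation is continuous under pointwise limits. We also define $\mathcal T_r\psi(q)=\dot Q(r)$, where $Q$ is a positive solution on $[0,r]$ of
$$\ddot Q=8Q^2,\qquad\dot Q(0)=\psi(Q(0)),\qquad Q(r)=q.\tag{3.3}$$
This is the method of characteristics for (1.4).

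**Lemma 3.2.** *For $\psi\in\mathcal K$, problem (3.3) has at most one positive solution. Suppose that $\psi_n\to\psi$ in $\mathcal K$, and that $\psi_n(q_1)\ge0$ for some $q_1$ and all large $n$.*

1. *If $\psi_n$ are exponents of elementary pairs, then the exponents after time $r$ of the kicked evolution converge to $\mathcal T_r\psi$, which exists and tends to infinity with $q$.*
2. *If the functions $\mathcal T_r\psi_n$ exist, they converge to $\mathcal T_r\psi$.*

*Proof.* Let $Q,\tilde Q$ be positive solutions with $Q(0)<\tilde Q(0)$. Their Wronskian $Q\dot{\tilde Q}-\tilde Q\dot Q$ is nonnegative at $0$, because $\psi(q)/q$ is nondecreasing. Its derivative is $8Q\tilde Q(\tilde Q-Q)$. So $\tilde Q/Q$ is nondecreasing, and the two solutions cannot agree at $r$.

For (1), let $\psi^{(j)}$ be the exponent after $j$ of the $N$ steps. Put $Q_N=q$, and define $Q_j>0$ backwards by $Q_j+\tau_j\psi^{(j)}(Q_j)=Q_{j+1}$. This is possible since $p+\tau_j\psi^{(j)}(p)$ is convex, nonpositive at $0$, and tends to infinity. With $P_j=\psi^{(j)}(Q_j)$, formula (3.1) gives
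$$Q_{j+1}=Q_j+\tau_jP_j,\qquad P_{j+1}=P_j+\tau_j\phi_n(Q_{j+1}).\tag{3.4}$$
The polygon through the $Q_j$ is convex. If $Q_0\ge q_1$, then $P_0\ge0$ and so $Q_0\le q$. Hence all $Q_j$ are at most $\max(q,q_1)$, and by (3.4) the $P_j$ are bounded.

Every subsequential limit is therefore a nonnegative solution of $\ddot Q=8Q^2$ with $Q(r)=q$. It has no interior zero, since a double zero forces $Q\equiv0$. If $Q(0)=0$, the monotonicity of $\psi_n(p)/p$ gives $\dot Q(0)\le0$, and again $Q\equiv0$. So the limit solves (3.3), and uniqueness gives convergence.

For $q>q_1$ we have $\dot Q(r)>0$, by convexity. As the limit belongs to $\mathcal K$, it tends to infinity. The same compactness argument proves (2). ∎

In case (L) put $\psi(\cdot,s)=\mathcal T_s\psi_0$, where $\psi_0$ is the exponent of $\xi$. In case (W) define $\psi(\cdot,s)$ by (1.5).

**Proposition 3.3.** *For the kicked equation, $(\rho_n(0,t),Y_t^n)$ has distribution $\kappa\,\mathrm{Leb}\otimes\mathbf P^n_t$ under $\mathbb M$, where $\mathbf P^n_t$ is a Lévy law. Let $r_1<\dots<r_k<t$, let $\lambda_j\ge0$, and put $\mathcal J_j=\mathcal J_{\lambda_j,f_j}$. The exponent of $\rho_n(\cdot,t)-\rho_n(0,t)$ with the mark $\sum_j(\lambda_jD_{r_j}+N_{r_j,f_j})$ converges to*
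$$\mathcal T_{r_1}\mathcal J_1\,\mathcal T_{r_2-r_1}\mathcal J_2\cdots\mathcal T_{r_k-r_{k-1}}\mathcal J_k\,\psi(\cdot,t-r_k).\tag{3.5}$$

*Proof.* The path $\gamma_x$ is obtained by composing the maps $b$ of the successive steps, and it avoids the jumps before time $t$. Apply Lemma 3.1 at each step, adding the new marks at the times $t-r_j$. A kick vanishes at the origin, so it does not change the level. In case (L) all means vanish and each factor $k$ is $1$.

In case (W), the first step produces the profile $(y-x)/\tau_0$, with level $c=y/\tau_0$, so $dy=\tau_0\,dc$. The mean at time $s$ is $-1/s$. The factors $1+\tau/s$ multiply with $\tau_0$ to give $t$. Here (3.4) holds with $Q_0=0$. So the unmarked exponent converges to $\dot Q(s)$, where $Q(0)=0$ and $Q(s)=q$. Since $\dot Q^2-\frac{16}3Q^3$ is constant, this is (1.5).

The rest follows from Lemma 3.2 and the continuity of $\mathcal J$. The hypothesis on $q_1$ holds at time $0$ in case (L), where $\psi_n\ge0$. It holds at each time $t-r_j$ because the limiting exponent tends to infinity, a property that $\mathcal J$ preserves. ∎

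## 4. The Lévy structure of the solution

*Proof of Theorem 1.5.* By Skorokhod's representation we may assume, along a subsequence, that $w_n\to W$ and $\xi_n\to\xi$ almost surely, with $K_n$ and $K_n'$ almost surely bounded. In case (W), read $y$ for $c$ below. By Lemmas 2.1 and 2.2, $u_n(\cdot,s)\to u(\cdot,s)$ locally uniformly, and $\gamma^n_x\to\gamma_x$ for each fixed $x$, $\mathbb M$-a.e.

*Step 1: convergence of the profiles.* Let $s$ be $t$ or one of the times $t-r_j$. The unmarked exponents converge and satisfy $0\le\psi_n(q,s)\le q\psi_n(1,s)$ for $q\le1$. So the Lévy laws of the increments of $\rho_n(\cdot,s)$ converge in the Skorokhod space.

Put $\Lambda_n=u_n(1,s)-u_n(0,s)$. It differs from $\rho_n(0,s)$ by a function of the increments. So the joint distribution of $\Lambda_n$ and the increments is again a multiple of Lebesgue measure times the Lévy law. Also $\Lambda_n$ converges a.e.

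It follows that $\rho_n(\cdot,s)$ is tight under the finite measure $\mathbb M|_{\{|c|\le C\}}$. Its limit laws are dominated by a multiple of Lebesgue measure times the limiting Lévy law. Any limit taken jointly with $u$ is the derivative of $u(\cdot,s)$. Hence $\rho(\cdot,s)$ is càdlàg with no fixed jump, and $\rho_n(\cdot,s)\to\rho(\cdot,s)$ in the Skorokhod space, in measure on $\{|c|\le C\}$.

*Step 2: characteristics avoid shocks.* Fix $x$ and $s<t$. The point $z=\gamma_x(s)$ maximizes $u(\cdot,s)+G$, where $G=\mathcal L(\cdot,s;x,t)$. Suppose $\rho(\cdot,s)$ jumps at $z$, and take a rational $\alpha$ strictly between its two limits. Then $z$ is a strict local maximum of $y\mapsto G(y)+\alpha y$.

Such points form a countable set that depends only on the force after time $s$. Since $\rho(\cdot,s)$ has no fixed jump, Fubini's theorem shows that it a.e. has no jump in this set. Together with Step 1, this gives $Y_t^n(x)\to Y_t(x)$ and $\rho_n(0,t)\to\rho(0,t)$, in measure on $\{|c|\le C\}$.

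*Step 3: no mass escapes.* We show that for every $R$,
$$\lim_{C\to\infty}\sup_n\ \mathbb M\big(|\rho_n(0,t)|\le R,\ |c|>C\big)=0.\tag{4.1}$$
Let $v_n(y)$ be the value of $\rho_n(0,t)$ for the wedge at $y$. It is nondecreasing in $y$, by Lemma 2.1(2). Choose $\delta>0$ with $\delta\psi_n(1,t)\le1/(4t)$ for all $n$, where $\psi_n$ is now the wedge exponent.

Let $y$ be large, and let $E_y$ be the event that $v_n(2y)\le R$ and $K_n\le y^{1/40}$. On $E_y$, Lemma 2.1(1) gives, for $y'\in[y,2y]$,
$$\mathcal L_n(y';0)-\mathcal L_n(y';-\delta y)\ge\frac{\delta y^2}{2t}.$$
So the solution from the wedge at $y'$ is at most $R$ at the origin, and its supremum over $[-\delta y,0]$ is at least $y/2t$. Integrate over $y'$, and use Proposition 3.3 and Doob's inequality for the exponential of the increments:
$$y\,\mathbb P(E_y)\le t\int_{-\infty}^Re^{\delta y\psi_n(1,t)-y/2t+v}\,dv\le t\,e^{R-y/4t}.$$
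The event $v_n(-2y)\ge-R$ is treated in the same way, using $[0,\delta y]$. Hence $B_n=\sup\{|y|:|v_n(y)|\le R\}$, with $\sup\emptyset=0$, has all moments bounded uniformly in $n$. This proves (4.1) in case (W).

In case (L), put $y^*=\gamma^n_0(0)$. Then $\rho_n(0,t)=v_n(y^*)$, so $|\rho_n(0,t)|\le R$ implies $|y^*|\le B_n$. Comparing the maximizer $y^*$ with $y^*\pm1$ gives
$$|c|\le K_n'(2+B_n)^{3/4}+C_t(1+K_n)^8(2+B_n)^2 .$$
The right side does not depend on $c$. It is bounded in $L^{7/5}$, because $K_n'$ is independent of $B_n$. This proves (4.1).

*Step 4: conclusion.* Let $h\in C_c(\mathbb R)$, and let $\Gamma$ be a bounded continuous function of finitely many values of a path. By Steps 2 and 3,
$$\int h(\rho(0,t))\,\Gamma(Y_t)\,d\mathbb M=\lim_n\ \kappa\Big(\int h\Big)\,\mathbf E^n_t\Gamma .$$
So $(\rho(0,t),Y_t)$ has a product distribution, and $Y_t$ has stationary independent increments. The exponentials in Proposition 3.3 are bounded in $L^2$, so the exponent of the limit is (3.5). ∎

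The solution of $\ddot Q=8Q^2$ with $Q(0)=0$ and $\dot Q(0)=p>0$ explodes at time
$$\int_0^\infty\frac{dz}{\sqrt{p^2+\frac{16}3z^3}}=\Big(\frac{p_*}p\Big)^{1/3}.\tag{4.2}$$

**Lemma 4.1.** *Under $\mathbf P_t$, for $0<r<t$, the process $D_r$ is compound Poisson, without drift, with jump rate $p_*/r^3$.*

*Proof.* The Laplace exponent of the subordinator $D_r$ is $g(\lambda)=-\mathcal T_r(\psi(\cdot,t-r)-\lambda)(0+)$. We must show that $\sup_\lambda g(\lambda)=p_*/r^3$.

Let $Q$ solve the corresponding problem (3.3), and put $p=-\dot Q(r)$. If $p>0$, then $Q(r-\cdot)$ dominates the solution started from $(0,p)$. So $p\le p_*/r^3$ by (4.2), and $g\le p_*/r^3$.

Suppose $\sup g<p_*/r^3$. Letting $q\to0$, we see that $Q(0)$ and $\dot Q(0)$ stay bounded uniformly in $\lambda$. This contradicts $\dot Q(0)=\psi(Q(0),t-r)-\lambda$. ∎

In particular $x\mapsto\gamma_x(t-r)$ is a step function, and each of its values is taken at a rational $x$. By Step 2, none of these values is a shock. So $Y_t$ is càdlàg, and its jumps have the meaning given in Notation 1.1.

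## 5. Structure of shocks in the stationary state

Let $G$ be a function of positive excursions with $0\le G\le1$ and $\mathbb N^*(1-G)<\infty$. Put
$$\psi_G(q)=\tfrac12\mathbb N^*\big(Ge^{-2qZ}-1+2qZ\big).$$
Then $\psi_G\in\mathcal K$ and $\psi_G\le\psi_1=\psi_*$. We use three known facts.

**(S1) Excursion theory** ([1]; see [17, §2] and [18, §2]). Take a Poisson collection of snakes of intensity $\alpha\mathbb N_0$. The boundary sizes of its excursions above and below $0$ are the jumps of a continuous-state branching process with mechanism $\sqrt{8/3}\,v^{3/2}$, started from $\alpha$. The integral of this process is the total local time at $0$. Given this process, the excursions are independent, with fair signs and with laws $\mathbb N^*(\cdot\mid Z=z)$.

**(S2) Special Markov property** [17, §2.3]. Under $\mathbb N_0$, given the snake truncated at level $r$, the sub-snakes that start when paths first hit $r$ form a Poisson collection of intensity $\mathcal Z_r\mathbb N_r$. Here $\mathcal Z_r$ is the exit measure.

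**(S3) The occupation equation** [12, 23]. For $\mu,\lambda\ge0$, the function $v(z)=\mathbb N_z(1-e^{-\mu\ell^0-\lambda\ell^r})$ is continuous, tends to $0$ at infinity, and solves
$$\tfrac12v''=2v^2-\mu\delta_0-\lambda\delta_r .$$

We need the following consequence of (S1). Give weight $G^+$ to each excursion above $0$, and weight $G^-$ to each reflected excursion below $0$. Then $v=\mathbb N_0\big(1-e^{-\mu\ell^0}\prod G^+\prod G^-\big)$ is the largest root of
$$\psi_{G^+}(v/2)+\psi_{G^-}(v/2)=\mu.\tag{5.1}$$

Indeed, after Lamperti's time change the excursions are the atoms of two Poisson processes of intensity $ds\otimes\frac12\mathbb N^*$. They are stopped when $L_s$, equal to $\alpha$ plus the compensated sum of their boundary sizes, hits zero. The hitting time is the total local time at $0$. For the root $v$ of (5.1), the product of $e^{-vL_s-\mu s}$ and the weights seen up to time $s$ is a martingale, bounded up to the hitting time. Optional stopping and the exponential formula for Poisson measures give the claim.

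**Proposition 5.1.** *For $r>0$ and $\lambda\ge0$ put $G'=e^{-\lambda\ell^r}\prod G$, the product being over the excursions above level $r$. Then $\psi_{G'}(q)=\mathcal T_r(\psi_G-\lambda)(q)$ for all large $q$.*

*Proof.* Fix $\mu>0$, and put
$$v(z)=\mathbb N_z\Big(1-e^{-\mu\ell^0-\lambda\ell^r}\prod_{\text{above }r}G\Big),\qquad F=e^{-\mu\ell^r}.$$
Write $q_0=v(0)/2$ and $q_r=v(r)/2$. Apply (5.1) at level $0$ under $\mathbb N_0$, and at level $r$ under $\mathbb N_r$:
$$\psi_{G'}(q_0)+\psi_*(q_0)=\mu,\qquad\psi_G(q_r)+\psi_F(q_r)=\lambda.\tag{5.2}$$

Put $\tilde\lambda=\psi_*(q_r)+\psi_F(q_r)\ge\lambda$ and $\tilde v(z)=\mathbb N_z(1-e^{-\mu\ell^0-\tilde\lambda\ell^r})$. The function $\psi_*+\psi_F$ is convex and negative at $0$, so (5.1) gives $\tilde v(r)=v(r)$. By (S2), both $v(0)$ and $\tilde v(0)$ equal
$$\mathbb N_0\big(1-e^{-\mu\ell^0_{\rm tr}-v(r)\mathcal Z_r}\big),$$
where $\ell^0_{\rm tr}$ is the local time of the truncated snake.

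Outside $[0,r]$, (S3) gives $|\tilde v'|=\sqrt{8/3}\,\tilde v^{3/2}=2\psi_*(\tilde v/2)$. The jumps of $\tilde v'$ at $0$ and $r$ are $-2\mu$ and $-2\tilde\lambda$. With (5.2) this yields
$$\tilde v'(0+)=-2\psi_{G'}(q_0),\qquad\tilde v'(r-)=2\psi_F(q_r)=2\big(\lambda-\psi_G(q_r)\big).$$
So $Q(s)=\tilde v(r-s)/2$ is a positive solution of $\ddot Q=8Q^2$ on $[0,r]$, with
$$\dot Q(0)=\psi_G(Q(0))-\lambda,\qquad Q(r)=q_0,\qquad\dot Q(r)=\psi_{G'}(q_0).$$
By the first equation in (5.2), $q_0$ ranges over a half-line as $\mu$ varies. ∎

*Proof of Theorem 1.6.* The positive solutions of $\dot Q=\psi_*(Q)$ solve $\ddot Q=8Q^2$ and extend to all earlier times. So $\mathcal T_s\psi_*=\psi_*$, and Theorem 1.5 gives the invariance.

Put $r_0=0$, $f_0=0$ and $G_k=e^{-f_k(2Z)}$. Define recursively
$$G_{j-1}=e^{-f_{j-1}(2Z)}\,e^{-\lambda_j\ell^{r_j-r_{j-1}}}\prod_{\text{above }r_j-r_{j-1}}G_j .$$
Local times and excursions above a level add up over the excursions above any lower level. Hence
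$$G_0=\exp\Big(-\sum_j\Big(\lambda_j\ell^{r_j}+\sum_if_j(2Z_i^{r_j})\Big)\Big),$$
and $\psi_{G_0}$ is the exponent of $Y_*$.

Since $\Pi_{\psi_G}(dm)=\frac12\mathbb N^*(G;2Z\in dm)$, multiplying $G$ by $e^{-f(2Z)}$ applies $\mathcal J_{0,f}$ to $\psi_G$. By Proposition 5.1 and induction, $\psi_{G_0}$ equals (3.5) with $\psi(\cdot,t-r_k)=\psi_*$. At each stage the identity extends from large $q$ to all $q>0$, because both sides belong to $\mathcal K$ and so are analytic.

Thus $\mathbf P_t$ is the law of $Y_*$. Comparing the jumps, for a countable determining family of functions $f$, gives (1) and (2). Part (3) is Lemma 4.1. ∎

## 6. Convergence to the stationary state

We show that near a fixed point every solution coincides with the wedge solutions, for a whole interval of wedges. The idea of describing a general profile by pieces of wedge profiles comes from Hammond's work on last passage percolation [11].

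**Proposition 6.1.** *Fix $x_0$, times $0<s<t$ and an admissible $U_0$. Almost surely there are a point $z$, a number $\delta>0$, and a bounded open interval $I$ containing the starting point of the maximizer ending at $x_0$, with the following property. Every geodesic from $I\times\{0\}$ to $[x_0-\delta,x_0+\delta]\times\{t\}$ passes through $(z,s)$.*

*Proof.* Let $\gamma^y_x$ be the rightmost geodesic from $(y,0)$ to $(x,t)$. By Lemma 4.1, for almost every $y$ the map $x\mapsto\gamma^y_x(s)$ is almost surely a step function. By Lemma 2.3 the probability of this event does not depend on $y$. So it equals one for every $y$.

Replacing $W(x,r)$ by $W(x,t)-W(x,t-r)$ preserves the law of $W$ and reverses geodesics in time. Hence $y\mapsto\gamma^y_{x_0}(s)$ is also almost surely a step function.

By Lemma 2.2, almost surely the maximizer for $U_0$ is unique, and so are the geodesics from $\mathbb Q$ to $x_0+\mathbb Q$. Let the maximizer start at $y^*$ and pass through $(z,s)$. The geodesic from $y^*$ to $x_0$ is unique. So the step function $y\mapsto\gamma_{x_0}^y(s)$ is continuous at $y^*$, and therefore equals $z$ near $y^*$. Choose rationals $y_1<y^*<y_2$ at which it equals $z$.

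For the same reason $\gamma^{y_i}_x(s)=z$ for $x$ near $x_0$ and $i=1,2$. Choose a rational $\delta>0$ with
$$\gamma^{y_1}_{x_0-\delta}(s)=\gamma^{y_2}_{x_0+\delta}(s)=z .$$
These two geodesics are unique, so they enclose all geodesics with intermediate endpoints. Take $I=(y_1,y_2)$. ∎

Let $\tilde U_0$ be any admissible potential whose maximizers ending in a window around $x_0$, contained in $[x_0-\delta,x_0+\delta]$, all start in $I$. After time $s$, their rightmost maximizers are the rightmost geodesics from $(z,s)$. By Lemma 2.1(2), at every point $(x',s')$ lying between two of them with $s'\ge s$,
$$\tilde u(x',s')=\tilde u(z,s)+\mathcal L(z,s;x',s').\tag{6.1}$$
So inside the window, the velocity at time $t$ and all observables with lags below $t-s$ do not depend on $\tilde U_0$. The wedge at any $y\in I$ is such a potential.

**Proposition 6.2.** *Let $U^n$ hypo-converge to an admissible $U_0$, with a common growth constant, and let $\varepsilon_n\to0$. Let $Y^{(n)}$ be the rescaled process of Theorem 1.4(2), for the potential $U^n$ and the scale $\varepsilon_n$. Then $Y^{(n)}$ converges in law to $Y_*$.*

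*Proof.* Let $\Gamma$ be a bounded continuous function of paths on $[-R,R]$. Let $Y^{(n),y}$ be the rescaled process for the wedge at $y$. Apply Proposition 6.1 to $U_0$ with $s=t/2$, choosing $I$ measurably among the rational intervals.

By Lemma 2.1(3), almost surely for all large $n$, every maximizer for $U^n$ that ends within $(R+1)\varepsilon_n^3$ of $x_0$ starts in $I$. Then $Y^{(n)}=Y^{(n),y}$ on $[-R,R]$ for all $y\in I$, by (6.1). Put $g(y,W)=\mathbf 1_I(y)/|I|$, so that $\int g\,d\mathbb M=1$ in case (W). We obtain
$$\mathbb E\,\Gamma(Y^{(n)})-\int g\,\Gamma(Y^{(n),y})\,d\mathbb M\to0.\tag{6.2}$$

Let $\mathbf Y$ be the increments from $x_0$ of the wedge observables at time $t$, for the countably many rescaled probes involved. By Theorem 1.5, $(\rho(x_0,t),\mathbf Y)$ has distribution $t\,\mathrm{Leb}\otimes\mathbf P$, where $\mathbf P$ is the law of a Lévy process in $\mathbb R^{\mathbb N}$. In (6.2) we may replace $g$ by its conditional expectation given this pair.

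That conditional expectation can be approximated in $L^1(\mathbb M)$ by functions of $\rho(x_0,t)$ and of the increments of $\mathbf Y$ outside a neighborhood of $x_0$. For large $n$, the process $Y^{(n),y}$ on $[-R,R]$ is independent of such a function. By the scaling (1.3), its law is the wedge law $\mathbf P_{t/\varepsilon_n}$. Therefore
$$\mathbb E\,\Gamma(Y^{(n)})-\mathbf E_{t/\varepsilon_n}\Gamma\to0 .$$

Finally, (4.2) shows that $p<p_*/t^3$ in (1.5). So the wedge exponent $\psi(\cdot,t)$ tends to $\psi_*$ as $t\to\infty$. By Lemma 3.2(2), the continuity of $\mathcal J$ and Theorem 1.6, the exponent (3.5) converges to that of $Y_*$. For Lévy processes this implies convergence in the Skorokhod space. ∎

*Proof of Theorem 1.4.* By conditioning, we may assume that the initial potentials are deterministic. Part (2) is Proposition 6.2 with $U^n=U_0$.

For (1), let $t_n\to\infty$ and put $U^n(y)=t_n^{-5}U_0(t_n^3y)$. By (1.3), $Y_{t_n}$ has the law of $Y^{(n)}$ with $t=1$, $x_0=0$ and $\varepsilon_n=1/t_n$. We have $U^n(y)\le K(1+|y|^{5/3})$ once $t_n\ge1$. Every subsequence has a hypo-convergent subsequence. If $U_0(y_0)$ is finite, then $U^n(y_0/t_n^3)\to0$, so the limit is nonnegative at the origin. It is therefore admissible, and Proposition 6.2 applies.

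For (3), both rescaled potentials converge locally uniformly to $0$, with a common growth constant. The rescaled window has half-length $R(t)/t^3\to0$. Apply Proposition 6.1 to the zero potential. By Lemma 2.1(3), with probability tending to one, the maximizers of both solutions ending in a slightly larger window start in $I$. By (6.1), the two velocities then coincide on the window. ∎

## References

1. C. Abraham and J.-F. Le Gall, Excursion theory for Brownian motion indexed by the Brownian tree, *J. Eur. Math. Soc.* 20 (2018).
2. Y. Bakhtin, E. Cator and K. Khanin, Space-time stationary solutions for the Burgers equation, *J. Amer. Math. Soc.* 27 (2014).
3. J. Bertoin, The inviscid Burgers equation with Brownian initial velocity, *Comm. Math. Phys.* 193 (1998).
4. J. Bertoin, N. Curien and I. Kortchemski, Random planar maps and growth-fragmentations, *Ann. Probab.* 46 (2018).
5. P. Bickel and M. Wichura, Convergence criteria for multiparameter stochastic processes and some applications, *Ann. Math. Statist.* 42 (1971).
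6. L. Carraro and J. Duchon, Équation de Burgers avec conditions initiales à accroissements indépendants et homogènes, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 15 (1998).
7. M.-L. Chabanol and J. Duchon, Lévy solutions of a randomly forced Burgers equation, *J. Stat. Phys.* 136 (2009).
8. G. Dal Maso, *An Introduction to Γ-Convergence*, Birkhäuser, 1993.
9. W. E, K. Khanin, A. Mazel and Ya. Sinai, Invariant measures for Burgers equation with stochastic forcing, *Ann. of Math.* 151 (2000).
10. P. Groeneboom, Brownian motion with a parabolic drift and Airy functions, *Probab. Theory Related Fields* 81 (1989).
11. A. Hammond, A patchwork quilt sewn from Brownian fabric, *Forum Math. Pi* 7 (2019).
12. I. Iscoe, A weighted occupation time for a class of measure-valued branching processes, *Probab. Theory Related Fields* 71 (1986).
13. D. Kaspar and F. Rezakhanlou, Kinetic statistics of scalar conservation laws with piecewise-deterministic Markov process data, *Arch. Ration. Mech. Anal.* 237 (2020).
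14. J. Kim and D. Pollard, Cube root asymptotics, *Ann. Statist.* 18 (1990).
15. P. Le Doussal, Equivalence of mean-field avalanches and branching diffusions: from the Brownian force model to the super-Brownian motion, arXiv:2203.10512.
16. P. Le Doussal and K. J. Wiese, First-principle derivation of static avalanche-size distribution, arXiv:1111.3172.
17. J.-F. Le Gall, The Markov property of local times of Brownian motion indexed by the Brownian tree, arXiv:2211.08041.
18. J.-F. Le Gall and E. Perkins, A stochastic differential equation for local times of super-Brownian motion, arXiv:2309.06899.
19. J.-F. Le Gall and A. Riera, Growth-fragmentation processes in Brownian motion indexed by the Brownian tree, arXiv:1811.02825.
20. L. Li, Global solutions for continuous-time Burgers equations and infinite-volume polymer measures, arXiv:2611.08355.
21. G. Menon and R. Srinivasan, Kinetic theory and Lax equations for shock clustering and Burgers turbulence, *J. Stat. Phys.* 140 (2010).
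22. M. Ouaki, Scalar conservation laws with white noise initial data, arXiv:2012.00200.
23. S. Sugitani, Some properties for the measure-valued branching diffusion processes, *J. Math. Soc. Japan* 41 (1989).
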